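\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=14cm,hcentering]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\newtheorem*{defn*}{Definition}
\newtheorem*{rmk*}{Remark}
\newtheorem*{warn*}{Warning}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Oo}{\mathcal O}
\newcommand{\BP}{\mathrm{BP}}
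\newcommand{\MU}{\mathrm{MU}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\BPn}[1]{\BP\langle #1\rangle}
\newcommand{\Zj}{\Z_p\langle j\rangle}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ho}{\mathrm{ho}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pend}{\unskip\nobreak\hfill$\triangleleft$}

\title{Commutative forms of $\BPn{2}$ at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that at every prime $p$, some form of the truncated Brown--Peterson spectrum $\BPn{2}$ is an $\EE_\infty$-ring. This was known for $p=2$ and $p=3$, by way of modular and Shimura curves. At odd primes we also classify the $p$-complete $\EE_\infty$-forms: once the formal group at the supersingular point is fixed, they are parametrized by $\Z_p^{\,p}$.

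The proof builds $\BPn{2}$ from two ind-separable pieces, on which coherent structure is automatic, and from an affine line, whose coordinate we find by a contraction argument.
\end{abstract}

\tableofcontents
\setcounter{secnumdepth}{0}

\section{Introduction}
\subsection{Overview}
\subsubsection*{Truncated Brown--Peterson spectra}
May asked whether the Brown--Peterson spectrum $\BP$ is an $\EE_\infty$-ring \cite{May}, and the same question arises for its truncations $\BPn{n}$. As a ring, $\BPn{n}$ depends on which generators of $\BP_*$ are killed. It is customary to allow any choice.

\begin{defn*}
A \emph{form of $\BPn{n}$} is a $p$-local homotopy commutative ring spectrum $X$ with an orientation $\BP\to X$ for which $\Z_{(p)}[v_1,\dots,v_n]\to\pi_*X$ is an isomorphism. A \emph{$p$-complete form} is defined in the same way with $\Z_p$ in place of $\Z_{(p)}$. A \emph{commutative form} is an $\EE_\infty$-ring whose underlying homotopy ring is a form.
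\pend\end{defn*}

For $n\leq 1$, the integers and the Adams summand are commutative forms. For $n\geq 4$ there are none, by theorems of Lawson \cite{Lawson} at $p=2$ and of Senger \cite{Senger} at odd primes. For $n=2$, Hill and Lawson obtained a commutative form at $p=3$ from a Shimura curve \cite{HL}, and Lawson and Naumann obtained one at $p=2$ from elliptic curves with $\Gamma_1(3)$-structure \cite{LN}. Both constructions need an arithmetic curve of exactly the right shape, and they leave the case $p\geq5$ open. The strongest result we know of there is due to Hahn and Wilson, who construct $\EE_3$-forms for all $n$ and $p$ \cite{HW}. Those are the forms used in algebraic $K$-theory, see e.g.\ \cite{ABM}.

We settle the case $n=2$ at all remaining primes. No arithmetic curve is involved.

\subsubsection*{Separable pieces}
In \cite{Ramzi}, Ramzi shows that a separable commutative algebra in a homotopy category lifts uniquely to an $\EE_\infty$-algebra, and that the spaces of maps out of it are discrete. He extends this to ind-separable algebras, which accounts for the Goerss--Hopkins--Miller theorem. We apply these results to two pieces of the ring we want that are ind-separable.

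Think of a form of $\BPn{2}$ as a weighted projective line with coordinates $v_1,v_2$. It is glued from a formal disc around the supersingular point $v_1=0$ and the affine line $v_1\neq0$. Over the disc, we have fixed points of Morava $E$-theory, so there is nothing to choose. Over the line, the formal group has height one and is encoded by a tower of \'etale covers, which is ind-separable over the line. What is left is the line itself, that is, a function $j$ on the punctured disc with a simple pole.

The constraint on $j$ was found by Lawson and Naumann \cite{LN}: the ring $\Zj$ must be closed under the $K(1)$-local power operation $\theta$. They fix a formal group law over $\Z_{(p)}[v_1,v_2]$ and test this condition. We instead regard it as an equation for $j$, solve it, and only then produce the formal group.

\subsection{Main results}
\begin{thmx}[Theorem \ref{thm:existence} and Proposition \ref{prop:distinct}]\label{thmA}
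For every prime $p$, there is a commutative form of $\BPn{2}$. For odd $p$ there is a continuum of them which are pairwise inequivalent, even as homotopy ring spectra.
\end{thmx}

We only treat odd primes; the case $p=2$ is the theorem of \cite{LN}. Inverting $v_2$ gives an $\EE_\infty$-form of the Johnson--Wilson spectrum $E(2)$ at every prime. For the $K(2)$-localization of $E(2)$, an $\EE_\infty$-structure was already known \cite{BR}.

\begin{rmk*}
The underlying spectrum of a form does not depend on the form. This is due to Angeltveit and Lind after $p$-completion \cite{AL}, and to Lee $p$-locally at odd primes \cite{Lee}. So Theorem \ref{thmA} also puts an $\EE_\infty$-structure on the usual spectrum $\BPn{2}$ for odd $p$.
\pend\end{rmk*}

\begin{warn*}
We do not claim that our formal group laws are the ones obtained by killing the Hazewinkel or Araki generators, nor that there is an $\EE_\infty$-map from $\MU$ to our forms.
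\pend\end{warn*}

A form $X$ has a \emph{special fibre}: the graded formal group law over $X_*[v_2^{-1}]/(p,v_1)=\F_p[v_2^{\pm1}]$, taken up to strict isomorphism. Our construction finds every commutative form, up to completion.

\begin{thmx}[Theorem \ref{thm:classification}]\label{thmB}
Let $p$ be odd, and let $\overline G$ be a graded $p$-typical formal group law over $\F_p[v_2^{\pm1}]$ whose $p$-series has leading term $v_2x^{p^2}$. The equivalence classes of $p$-complete commutative forms of $\BPn{2}$ with special fibre $\overline G$ are in bijection with $\Z_p^{\,p}$.
\end{thmx}

Both theorems rest on the following statement. Here $w=v_1^{p+1}/v_2$ is the parameter on the supersingular disc, and $\theta$ is the operation on $\Z_p((w))^\wedge_p$ that comes from Morava $E$-theory.

\begin{thmx}[Theorem \ref{thm:stable}]\label{thmC}
For all $a_0,\dots,a_p\in\Z_p$, there is a unique Laurent series
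\[ j\in w^{-1}+a_0+a_1w+\dots+a_pw^p+w^{p+1}\Z_p[[w]] \]
such that $\theta(j)\in\Zj$.
\end{thmx}

\subsection{Outline}
Section \ref{sec:gen} collects what we need about separable algebras, $K(1)$-local rings and Morava $E$-theory. In Section \ref{sec:frob} we bound the poles of $\theta$ at the supersingular point, and in Section \ref{sec:coord} we deduce Theorem \ref{thmC}. Section \ref{sec:rings} turns a solution $j$ into a commutative form. Section \ref{sec:class} contains the classification.

\subsection{Conventions}
\begin{enumerate}
\item From now on $p$ is odd. A \emph{commutative ring} or \emph{algebra} in spectra means an $\EE_\infty$-one.
\item The $v_i$ are the Araki generators, so that $[p](x)=\sum^G_{i\geq0}v_ix^{p^i}$ with $v_0=p$. The classes of $v_1$ modulo $p$, and of $v_2$ modulo $(p,v_1)$, do not depend on the orientation.
\item We write $\hot$ for the $K(1)$-local tensor product, $\Zj$ for the $p$-completion of $\Z_p[j]$, and $\val$ for the $p$-adic valuation.
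\end{enumerate}

\setcounter{secnumdepth}{2}
\section{Generalities}\label{sec:gen}
This section describes the two rigid pieces of the construction. Nothing in it is new.

\subsection{Separable algebras}
An algebra $A$ is \emph{separable} if its multiplication has a section as a map of bimodules.

\begin{thm}[{\cite[Sections 2 and 3]{Ramzi}}]\label{thm:sep}
Let $\mathbf C$ be an additively symmetric monoidal $\infty$-category. A separable commutative algebra in $\ho(\mathbf C)$ has an essentially unique lift $A$ to a commutative algebra in $\mathbf C$. For any commutative algebra $X$ in $\mathbf C$, the space of commutative algebra maps $A\to X$ is discrete, and equal to the set of algebra maps $A\to X$ in $\ho(\mathbf C)$.
\end{thm}

\begin{cor}\label{cor:sep}
Let $B$ be a commutative ring spectrum. Let $C'$ be a separable graded-commutative $\pi_*B$-algebra, finitely generated and projective as a module. There is a commutative $B$-algebra $B'$ with $\pi_*B'=C'$ such that, for all commutative $B$-algebras $X$,
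\[ \map_B(B',X)\simeq\hom_{\pi_*B\text{-}\mathrm{alg}}(C',\pi_*X). \]
In particular, any diagram of such algebras $C'$ lifts to commutative $B$-algebras.
\end{cor}
\begin{proof}
Let $M$ be a retract of a finite sum of shifts of $B$. For every $B$-module $N$, we have $[M,N]=\hom_{\pi_*B}(\pi_*M,\pi_*N)$ and $\pi_*(M\otimes_BN)=\pi_*M\otimes_{\pi_*B}\pi_*N$. So $C'$ defines a separable commutative algebra in the homotopy category of $B$-modules, and Theorem \ref{thm:sep} applies.
\end{proof}

For algebras extended from $\pi_0B$, this is also a case of Lurie's \'etale rigidity \cite[Section 7.5]{HA}. We need the following ind-separable version.

\begin{lm}\label{lm:tower}
Let $B$ be a $K(1)$-local commutative ring, and let $C_1\to C_2\to\cdots$ be a tower of finite \'etale $\pi_0B$-algebras with an automorphism $\gamma$. Lift it to a tower $(B_k)$ with a $\Z$-action, and put $B_\infty=L_{K(1)}\colim_kB_k$.

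Let $X$ be a $K(1)$-local commutative $B$-algebra with a $\Z$-action. The space of $\Z$-equivariant $B$-algebra maps $B_\infty\to X$ is equivalent to the set of $\gamma$-equivariant $\pi_0B$-algebra maps $\colim_kC_k\to\pi_0X$.
\end{lm}
\begin{proof}
Apply Corollary \ref{cor:sep} to the algebras $C_k\otimes_{\pi_0B}\pi_*B$. This gives the lift, and shows that $\map_B(B_\infty,X)=\lim_k\hom(C_k,\pi_0X)$ is discrete. Its homotopy fixed points for $\Z$ are therefore its fixed points.
\end{proof}

\subsection{\texorpdfstring{$K(1)$}{K(1)}-local commutative rings}
Let $K=(\KU_p)^{h\mu_{p-1}}$ be the Adams summand. We have $\pi_*K=\Z_p[v^{\pm1}]$, where $v$ is the image of $v_1$. The group $\Gamma=1+p\Z_p$ acts on $K$ by Adams operations. Let $\gamma$ be the operation attached to $1+p$, so that $\gamma(v)=(1+p)^{p-1}v$. We use the following facts, for which we refer to \cite{Hopkins}.

\begin{enumerate}
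\item[(K1)] For every $K(1)$-local $X$, we have $X\simeq(X\hot K)^{h\Z}$, where $\Z$ acts on $K$ through $\gamma$.
\item[(K2)] For every $K(1)$-local commutative ring $X$, there is a natural operation $\theta$ on $\pi_0X$ such that $\psi(x)=x^p+p\theta(x)$ is a ring endomorphism. The unit map $\pi_0X\to X^0(B\Sigma_p)/\tr$ to the quotient by the transfer ideal is an isomorphism, and it identifies $\psi$ with the total power operation.
\item[(K3)] (McClure) If $\PP\{\xi\}$ is the free $K(1)$-local commutative ring on a class in degree $0$, then $\pi_*(\PP\{\xi\}\hot K)=\Z_p[\xi,\theta\xi,\theta^2\xi,\dots]^\wedge_p[v^{\pm1}]$.
\end{enumerate}

When $\pi_0X$ is torsion-free, the additivity of $\psi$ gives
\begin{equation}\label{eq:add}
\theta(x+y)=\theta(x)+\theta(y)-\sum_{i=1}^{p-1}\frac1p\binom pi x^{p-i}y^i.
\end{equation}

\begin{lm}[The Igusa tower]\label{lm:igusa}
Let $X$ be a $K(1)$-local complex orientable commutative ring with $\pi_*X=\pi_0X[v_1^{\pm1}]$, where $\pi_0X$ is $p$-complete and torsion-free. Then $\pi_*(X\hot K)=V_X[v^{\pm1}]$, where $V_X$ is $p$-complete and torsion-free, and $v\equiv v_1$ modulo $p$. The ring $V_X/p$ is the union of a tower of $\Gamma/\Gamma^{p^k}$-Galois extensions of $\pi_0X/p$, compatibly with base change in $X$.
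\end{lm}
\begin{proof}
By Landweber exactness, $\KU_*X$ is flat over $X_*$ and classifies isomorphisms between the formal group law of $X$ and the multiplicative one. Over $X_*/p$ both laws have height one, so by Lazard's theorem these isomorphisms form a torsor under $\Z_p^\times$. Passing to $\mu_{p-1}$-invariants gives the $\Gamma$-torsor $K_*X/p$. It is concentrated in degrees divisible by $2p-2$, because $K_*X=K_*\otimes_{\BP_*}\BP_*\BP\otimes_{\BP_*}X_*$. Finally, $X\hot K$ is the $p$-completion of $X\otimes K$, and $v_1$ is invariant modulo $p$.
\end{proof}

\subsection{The supersingular disc}
Fix $\overline G$ as in Theorem \ref{thmB}, for example the Honda formal group law. It sends each $v_i$ with $i\geq3$ to a scalar multiple of a power of $v_2$. Lifting the scalars to $\Z_p$, we obtain a graded $p$-typical law over $\Z_p[v_1,v_2^{\pm1}]$. Let $W=W(\F_{p^2})$, and extend this law to
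\[ E_*=W[[u_1]][u^{\pm1}],\qquad |u|=2,\quad v_1=u_1u^{p-1},\quad v_2=u^{p^2-1}. \]
Rescaling by $u$ gives a formal group law $G$ with coefficients in $\Z_p[u_1]\subset E_0$. It is a universal deformation \cite{LT} of its reduction, which is $\overline G$ with $v_2$ set equal to $1$. We denote this reduction by $\overline G$ as well. Let $E$ be the associated Morava $E$-theory.

\begin{thm}[Goerss--Hopkins--Miller {\cite{GH,Rezk}}; see {\cite[Section 4]{Ramzi}}]\label{thm:GHM}
The homotopy ring spectrum $E$ has an essentially unique commutative ring structure. Its space of automorphisms is discrete, and equal to the automorphism group of the pair $(\F_{p^2},\overline G)$.
\end{thm}

\begin{cons}\label{cons:disc}
Let $H=\mu_{p^2-1}\rtimes\mathrm{Gal}(\F_{p^2}/\F_p)$. It acts on $E_*$, with $\zeta\in\mu_{p^2-1}$ acting by $u\mapsto\zeta u$ and $u_1\mapsto\zeta^{1-p}u_1$, and with the Galois group acting on $W$. This action fixes the graded formal group law, and by Theorem \ref{thm:GHM} it lifts to the commutative ring $E$. We set
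\[ D=E^{hH},\qquad L=L_{K(1)}D,\qquad w=u_1^{p+1}=v_1^{p+1}/v_2,\qquad\Lambda=\Z_p((w))^\wedge_p. \]
The order of $H$ is prime to $p$, so $\pi_*D=E_*^H$ and $D$ inherits the orientation of $E$. The homotopy of $D$ and $L$ is concentrated in degrees divisible by $2p-2$, and
\begin{equation}\label{eq:piD}
\pi_{m(2p-2)}D=v_1^m\,w^{-\lfloor m/(p+1)\rfloor}\,\Z_p[[w]]\ \subset\ v_1^m\Lambda=\pi_{m(2p-2)}L .
\end{equation}
By (K2), the ring $\Lambda$ carries operations $\psi$ and $\theta$. They are the restrictions of those on $\Lambda_E=\pi_0L_{K(1)}E=W((u_1))^\wedge_p$.
\pend\end{cons}

\section{The Frobenius lift near the supersingular point}\label{sec:frob}
The endomorphism $\psi$ does not preserve $\Z_p[[w]]$. Here we show that its poles are as small as possible modulo each power of $p$, and that the first one really occurs.

\begin{nota}
Put $z=p/w$, and let
\[ \Oo=\Big\{\sum_bf_bw^b\in\Lambda:\val(f_b)\geq-b\Big\},\qquad
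\Oo_E=\Big\{\sum_if_iu_1^i\in\Lambda_E:(p+1)\val(f_i)\geq-i\Big\}. \]
These are the complete local rings $\Z_p[[w,z]]/(wz-p)$ and $W[[u_1,z]]/(u_1^{p+1}z-p)$. In each of them, an element is a unit if and only if its coefficient $f_0$ is a unit. We have $\Oo=\Oo_E\cap\Lambda$.
\pend\end{nota}

\begin{prop}\label{prop:frob}
We have $\psi(\Z_p[[w]])\subset\Oo$, and $\psi(w)=w^p(1+zU)$ for some unit $U\in\Oo^\times$.
\end{prop}

This is a version of the classical estimate for the canonical subgroup \cite[Chapter 3]{Katz}. Explicit formulas for power operations at height two are given in \cite{Rezk2,Zhu}. We give a direct proof, starting from the following standard description of power operations \cite{Ando,AHS,Strickland}.

Since $G$ is $p$-typical, we can write $[p]_G(x)=x\,q(x^{p-1})$, where $q(s)\equiv p+u_1s$ modulo $s^2$. With $s=x^{p-1}$, there is an inclusion of local rings
\[ A=E^0(B\Sigma_p)/\tr=E_0[[s]]/q(s)\ \subset\ S=E^0(BC_p)/\tr=E_0[[x]]/q(x^{p-1}). \]
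The total power operation is a ring map $P\colon E_0\to A$, and $P(c)\equiv c^p$ modulo $s$. Applied to the coordinate $y\in E^0(\mathbb{CP}^\infty)$, it gives a homomorphism of formal group laws $f\colon G\to P^*G$ over $S$. The series $f(y)$ is a unit multiple of $\prod_{i=0}^{p-1}(y+_G[i](x))$. In particular, $f'(0)$ is a unit multiple of $s$.

\begin{lm}\label{lm:unit}
We have $P(u_1)=u_1^p+sb$ for some unit $b\in A^\times$.
\end{lm}
\begin{proof}
Some $b\in A$ satisfies the equation. Suppose that it is not a unit, and work over
\[ \overline S=S/(p,u_1,x^p)=\F_{p^2}[x]/(x^p). \]
In this ring $s\neq0$ and $sx=0$, so $P(u_1)=0$. Hence $G$ and $P^*G$ both reduce to $\overline G$, and $f$ is an endomorphism of $\overline G$ over $\overline S$. The $p$-series of $\overline G$ is $h(y^{p^2})$ for some series $h(T)=T+\cdots$. Thus
\[ f\big(h(y^{p^2})\big)=h\big(f(y)^{p^2}\big). \]
Comparing coefficients of $y^{p^2}$ gives $f'(0)=f'(0)^{p^2}$. But $f'(0)$ is a unit multiple of $s$, so it is nonzero and nilpotent. This is a contradiction.
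\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:frob}]
Let $X=L_{K(1)}E$. As $u_1$ is invertible in $\Lambda_E$, the series $q$ has a unique root $\sigma\in p\Lambda_E$. The identification of $X^0(B\Sigma_p)/\tr=\Lambda_E[[s]]/q(s)$ with $\Lambda_E$ is evaluation at $\sigma$. By (K2) and naturality, the restriction of $\psi$ to $E_0$ is the composite
\[ E_0\xrightarrow{\ P\ }A\xrightarrow{\ s\mapsto\sigma\ }\Lambda_E. \]

Write $q(s)=\sum_iq_is^i$, and substitute $s=(p/u_1)a$. Dividing by $p$, the equation $q(s)=0$ becomes
\[ 1+a+\sum_{i\geq2}q_i\,z^{i-1}u_1^{\,pi-p-1}\,a^i=0. \]
The coefficients in the sum lie in the maximal ideal of $\Oo_E$ and tend to zero. By Hensel's lemma there is a solution $a\in\Oo_E^\times$. By uniqueness of the root,
\[ \sigma=(p/u_1)a=u_1^p\,z\,a. \]
This lies in the maximal ideal of $\Oo_E$, so evaluation at $\sigma$ is a ring map $A\to\Oo_E$. It follows that $\psi(E_0)\subset\Oo_E$. By Lemma \ref{lm:unit}, $\psi(u_1)=u_1^p(1+zU_0)$ with $U_0\in\Oo_E^\times$.

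Raising to the power $p+1$ gives $\psi(w)=w^p(1+zU)$ with $U\in\Oo_E^\times$. Since $\psi$ preserves $\Lambda$, both claims follow from $\Oo=\Oo_E\cap\Lambda$.
\end{proof}

\begin{rmk}\label{rmk:cont}
The proposition shows that $\psi(w^N\Z_p[[w]])\subset w^{pN}\Oo$. Hence $\psi(\sum f_bw^b)=\sum f_b\psi(w)^b$ for every power series in $\Z_p[[w]]$.
\pend\end{rmk}

\section{Stable coordinates}\label{sec:coord}
We now prove Theorem \ref{thmC}. Proposition \ref{prop:frob} is the only input from topology.

\begin{defn}
A \emph{coordinate} is an element $j\in w^{-1}+\Z_p[[w]]$. It is \emph{stable} if $\theta(j)\in\Zj$.
\pend\end{defn}

If $j$ is a coordinate and $t=1/j$, then $t\in w+w^2\Z_p[[w]]$. So every element of $\Lambda$ has a unique expansion $\sum_bf_bt^b$ with $f_b\to0$ as $b\to-\infty$. This gives a splitting
\begin{equation}\label{eq:split}
\Lambda=\Zj\oplus w\Z_p[[w]].
\end{equation}
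Let $\pr_j$ be the projection onto the second summand, and put $e(j)=\pr_j\theta(j)$. The stable coordinates are the zeros of $e$.

\begin{thm}\label{thm:stable}
For all $a_0,\dots,a_p\in\Z_p$, there is exactly one stable coordinate in
\[ \mathcal J=w^{-1}+a_0+a_1w+\dots+a_pw^p+w^{p+1}\Z_p[[w]]. \]
\end{thm}

\begin{nota}
For $f=\sum_bf_bw^b\in\Lambda$, put $\nu(f)=\inf_b\,(2\val(f_b)+b)$. We have $\nu(pf)=\nu(f)+2$ and $\nu(fg)\geq\nu(f)+\nu(g)$, and $\nu\geq0$ on $\Oo$. The condition $\nu\geq m$ is preserved by $p$-adically convergent sums.

The elements with $\nu\geq m$ are the sums $\sum_{a\geq0}p^aw^{m-2a}g_a$ with $g_a\in\Z_p[[w]]$. The elements of $\Oo$ are the sums $\sum_{a\geq0}p^aw^{-a}g_a$. Neither description changes if $w$ is replaced by $t$. So $\nu$ and $\Oo$ can be read off from the expansion in $t$, and in particular
\begin{equation}\label{eq:proj}
\nu(\pr_jf)\geq\nu(f)
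\end{equation}
for every coordinate $j$.
\pend\end{nota}

Fix $c\in\Z_p^\times$ lifting the residue class of $-U$, where $U$ is as in Proposition \ref{prop:frob}. The theorem follows from an estimate for the variation of $e$.

\begin{lm}\label{lm:variation}
Let $j$ be a coordinate, and let $\varepsilon\in w^{p+1}\Z_p[[w]]$ with $\nu(\varepsilon)=m$. Then
\[ \nu\big(e(j+\varepsilon)-e(j)+c\,w^{-p}\varepsilon\big)\geq m-p+1. \]
\end{lm}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Put $\mathcal N(j)=j+c^{-1}w^pe(j)$. As $e(j)\in w\Z_p[[w]]$, this defines a self-map of $\mathcal J$, and its fixed points are the stable coordinates in $\mathcal J$. By Lemma \ref{lm:variation},
\[ \nu\big(\mathcal N(j')-\mathcal N(j)\big)\geq\nu(j'-j)+1\qquad\text{for }j,j'\in\mathcal J. \]
On $\Z_p[[w]]$, the function $\nu$ defines the $(p,w)$-adic topology. So $\mathcal J$ is complete, and the contraction $\mathcal N$ has a unique fixed point.
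\end{proof}

It remains to prove the lemma. We first find the polar part of $\theta(j)$.

\begin{lm}\label{lm:polar}
Let $j$ be a coordinate, and write $\theta(j)=\sum_{k\geq0}d_kj^k+e(j)$. Then $d_{p+1}\equiv c$ modulo $p$, and $\nu(d_kj^k)\geq-p$ for all $k\neq p+1$.
\end{lm}
\begin{proof}
Write $j=w^{-1}\mu$, where $\mu=\mu(w)\in1+w\Z_p[[w]]$. For $b\geq1$ we have $\psi(w)^b-w^{pb}\in pw^{pb-1}\Oo$. By Remark \ref{rmk:cont}, it follows that $\psi(\mu)\equiv\mu(w^p)\equiv\mu^p$ modulo $p\Oo$. Now
\[ \theta(j)=\frac{w^{-p}}{p}\left(\frac{\psi(\mu)}{1+zU}-\mu^p\right)
=\frac{w^{-(p+1)}}{1+zU}\left(w\,\frac{\psi(\mu)-\mu^p}{p}-U\mu^p\right). \]
So $t^{p+1}\theta(j)$ lies in $\Oo$ and has the same residue class as $c$. Hence $d_{p+1}\equiv c$, and $\val(d_k)\geq k-p-1$ for all $k$.

For $k\leq p$ we have $\nu(d_kj^k)\geq-k\geq-p$. For $k\geq p+2$ we have $\nu(d_kj^k)\geq2(k-p-1)-k\geq-p$.
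\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:variation}]
Put $j'=j+\varepsilon=j(1+t\varepsilon)$, and note that $m\geq p+1$. In this proof, write $f\sim g$ to mean $\nu(f-g)\geq m-p+1$.

We first show that $\theta(j')\sim\theta(j)$, using \eqref{eq:add}. For $1\leq i\leq p-1$ we have
\[ \nu(j^{p-i}\varepsilon^i)\geq im-p+i\geq m-p+1. \]
Since $\varepsilon$ is divisible by $w^{p+1}$ and $\nu(\psi(w))\geq p$, Remark \ref{rmk:cont} gives $\nu(\psi(\varepsilon))\geq m+(p-1)(p+1)$. The same bound holds for $\nu(\varepsilon^p)\geq pm$. Thus $\nu(\theta(\varepsilon))\geq m+p^2-3\geq m-p+1$, as required.

Next, with $d_k$ as in Lemma \ref{lm:polar}, consider
\[ \sum_kd_kj'^k-\sum_kd_kj^k=\sum_kd_kj^k\big((1+t\varepsilon)^k-1\big). \]
As $\nu(t\varepsilon)\geq m+1$, every term with $k\neq p+1$ has $\nu\geq m-p+1$. The remaining term is
\[ d_{p+1}j^{p+1}\big((1+t\varepsilon)^{p+1}-1\big)\sim(p+1)d_{p+1}j^p\varepsilon\sim c\,w^{-p}\varepsilon. \]

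Together, these two computations give
\[ \theta(j')=\sum_kd_kj'^k+\big(e(j)-c\,w^{-p}\varepsilon\big)+r,\qquad\nu(r)\geq m-p+1. \]
Apply $\pr_{j'}$. It kills the first summand, which lies in $\Z_p\langle j'\rangle$. It fixes the second, which lies in $w\Z_p[[w]]$. We conclude by \eqref{eq:proj}.
\end{proof}

\begin{rmk}
The pole of $\theta(j)$ is what makes the equation solvable. Up to smaller terms, the derivative of $e$ is multiplication by $-cw^{-p}$ followed by a projection, and this is surjective. Its kernel accounts for the parameters $a_0,\dots,a_p$.
\pend\end{rmk}

\section{From coordinates to commutative rings}\label{sec:rings}
Throughout this section $j$ is a stable coordinate. We write $\theta(j)=\Phi(j)$, where $\Phi$ is a power series over $\Z_p$ whose coefficients tend to zero. We construct a commutative form by a chromatic fracture square, as is done in \cite{Behrens,LN}. The main step is its $K(1)$-local corner.

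\begin{prop}\label{prop:ordinary}
There is a map of $K(1)$-local commutative rings $T_j\to L$ which is injective on homotopy groups and has image $\Zj[\tilde v_1^{\pm1}]$, for some $\tilde v_1\in v_1\cdot(1+p\Z_p[[w]])$.
\end{prop}

\subsection{The affine line}
We begin by realizing $\Zj$ over the $K(1)$-local sphere. The presentation by two cells is modelled on \cite{Hopkins}.

\begin{lm}\label{lm:line}
There is a $K(1)$-local commutative ring $B$ with $\pi_0B=\Z_p\langle\xi\rangle$ and $\pi_*(B\hot K)=\Z_p\langle\xi\rangle[v^{\pm1}]$, which has the following property. Let $X$ be a $K(1)$-local commutative ring such that $\pi_0X$ is $p$-complete and $\pi_1X=0$. Then evaluation at $\xi$ identifies homotopy classes of commutative ring maps $B\to X$ with solutions of $\theta(x)=\Phi(x)$ in $\pi_0X$.
\end{lm}
\begin{proof}
By (K1) and (K3), we have $\pi_0\PP\{\xi\}=\Z_p[\xi,\theta\xi,\dots]^\wedge_p$. Define $B$ as the $K(1)$-local pushout of
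\[ L_{K(1)}\mathbb S\longleftarrow\PP\{\rho\}\longrightarrow\PP\{\xi\}, \]
where $\rho$ maps to $0$ on the left and to $\theta\xi-\Phi(\xi)$ on the right. The space of maps $B\to X$ is the fibre over $0$ of a self-map of $\Omega^\infty X$ that induces $x\mapsto\theta(x)-\Phi(x)$ on $\pi_0$. When $\pi_1X=0$, its components are as claimed.

By induction and \eqref{eq:add}, the image of $\theta^n\rho$ differs from $\theta^{n+1}\xi$ by an element of $\Z_p[\xi,\dots,\theta^n\xi]^\wedge_p$. So $\xi,\rho,\theta\rho,\dots$ are also topological polynomial generators of $\pi_0\PP\{\xi\}$. Therefore $\PP\{\xi\}\hot K$ is the $p$-completion of the free $\PP\{\rho\}\hot K$-module on the powers of $\xi$. This computes $\pi_*(B\hot K)$. The operation $\gamma$ fixes $\xi$, so (K1) gives $\pi_0B$.
\end{proof}

In particular, $j$ determines a map $B\to L$. We use it to identify $\pi_0B$ with $\Zj$.

\subsection{The formal group}
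The ring $B$ is not complex orientable. To fix this, we extend the Igusa tower of $L$ over the affine line and twist by it. The extension is the simplest case of the local-to-global results of \cite{KatzGabber}.

\begin{lm}\label{lm:AS}
For every $k$, base change along $\F_p[j]\to\F_p((w))$ is an equivalence between the groupoids of $\Z/p^k$-Galois extensions of these two rings.
\end{lm}
\begin{proof}
The decomposition $\F_p((w))=\F_p[j]\oplus w\F_p[[w]]$ is preserved by the Frobenius $\varphi$, and $\varphi-1$ is bijective on the second summand. By the Artin--Schreier sequence, base change is an isomorphism on \'etale cohomology with $\Z/p$-coefficients in all degrees. By induction on $k$ the same holds for $\Z/p^k$. The groupoids in question are controlled by $H^0$ and $H^1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ordinary}]
By Lemmas \ref{lm:igusa} and \ref{lm:AS}, the tower $V_L/p$ is the base change of a tower of $\Gamma/\Gamma^{p^k}$-Galois extensions of $\F_p[j]$. This lifts uniquely to a tower $(C_k)$ of Galois extensions of $\Zj$. Since $V_L$ is $p$-complete and $C_k$ is \'etale, the maps $C_k/p\to V_L/p$ lift uniquely to compatible $\gamma$-equivariant $\Zj$-algebra maps $C_k\to V_L$.

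Lemma \ref{lm:tower} now provides a $B$-algebra $B_\infty$ with a $\Z$-action, and an equivariant map $B_\infty\to L\hot K$. The map $K\to L\hot K$ is equivariant too. Their coproduct $B_\infty\hot K\to L\hot K$ is equivariant for the diagonal action on the source. We define
\[ T_j=(B_\infty\hot K)^{h\Z}\longrightarrow(L\hot K)^{h\Z}\simeq L. \]

We have $\pi_*(B_\infty\hot K)=C_\infty[v^{\pm1}]$, where $C_\infty$ is the $p$-completion of $\colim_kC_k$. On $C_\infty/p$, the map $\gamma-1$ has kernel $\F_p[j]$. It is also surjective. Indeed, an element of $C_k/p$ has trace zero when viewed in the Galois extension $C_{k+1}/p$, so it lies in the image of $\gamma-1$ by the additive form of Hilbert's Theorem 90.

Now $\gamma$ fixes $v$ modulo $p$, and $C_\infty$ is $p$-complete and torsion-free. So $\gamma-1$ is surjective on each $C_\infty v^m$, and its kernel is a $p$-complete torsion-free $\Zj$-module with reduction $\F_p[j]v^m$. It follows that
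\[ \pi_*T_j=\Zj[\alpha^{\pm1}], \]
where $\alpha$ has degree $2p-2$ and is congruent to $v$ modulo $p$.

By Lemma \ref{lm:igusa}, the image of $\alpha$ in $\pi_*L$ is $\lambda v_1$ with $\lambda\in1+p\Lambda$. In particular $\pi_*T_j\to\pi_*L$ is injective. Applying \eqref{eq:split} to $\log\lambda$, we factor $\lambda=\lambda_-\lambda_+$ with $\lambda_-\in1+p\Zj$ and $\lambda_+\in1+pw\Z_p[[w]]$. Then $\tilde v_1=\lambda_+v_1$ is the image of $\lambda_-^{-1}\alpha$, and it has the required properties.
\end{proof}

\subsection{Gluing}
\begin{thm}\label{thm:existence}
For every stable coordinate $j$, the commutative ring
\[ \widehat R_j=\tau_{\geq0}\big(T_j\times_LD\big) \]
is a $p$-complete form of $\BPn{2}$ with special fibre $\overline G$. It is the $p$-completion of a commutative form $R_j$ of $\BPn{2}$.
\end{thm}
\begin{proof}
The three rings $T_j$, $D$ and $L$ have homotopy only in degrees $m(2p-2)$. Let $m\geq0$ and $k=\lfloor m/(p+1)\rfloor$. By \eqref{eq:piD} and Proposition \ref{prop:ordinary}, after dividing by $\tilde v_1^m$, the Mayer--Vietoris map in degree $m(2p-2)$ is
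\[ \Zj\oplus w^{-k}\Z_p[[w]]\longrightarrow\Lambda. \]
It is surjective by \eqref{eq:split}. Expanding in $t=1/j$, we see that its kernel consists of the polynomials in $j$ of degree at most $k$. Hence
\[ \pi_*\widehat R_j=\Z_p[\tilde v_1,\tilde v_2],\qquad\tilde v_2=j\,\tilde v_1^{\,p+1}. \]
Note that in $\pi_*D$, the class $\tilde v_2$ is a unit multiple of $v_2$.

The free rational commutative ring spectrum $Q$ on classes in degrees $2p-2$ and $2p^2-2$ has polynomial homotopy groups. Map it to $\widehat R_j[1/p]$ by $\tilde v_1$ and $\tilde v_2$, and set
\[ R_j=\widehat R_j\times_{\widehat R_j[1/p]}Q. \]
Since $\Z_p+\Q=\Q_p$ and $\Z_p\cap\Q=\Z_{(p)}$, we get $\pi_*R_j=\Z_{(p)}[\tilde v_1,\tilde v_2]$, and $R_j\to\widehat R_j$ is a $p$-completion.

Being even and $p$-local, $R_j$ has an orientation $\BP\to R_j$. For degree reasons,
\[ v_1\mapsto c_1\tilde v_1,\qquad v_2\mapsto c_2\tilde v_2+c_3\tilde v_1^{\,p+1}\qquad\text{with }c_i\in\Z_{(p)}. \]
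For any orientation of $D$, the class $v_1$ is nonzero modulo $p$ and $v_2$ is nonzero modulo $(p,v_1)$. Mapping to $D$, we see that $c_1$ and $c_2$ are units. So $R_j$ is a form of $\BPn{2}$. The map to $D$ also identifies its special fibre with $\overline G$.
\end{proof}

Together with Theorem \ref{thm:stable}, this proves the existence statement in Theorem \ref{thmA}.

\section{Classification}\label{sec:class}
Call a coordinate \emph{normalized} if its constant term is zero. By Theorem \ref{thm:stable}, the normalized stable coordinates are parametrized by $(a_1,\dots,a_p)\in\Z_p^{\,p}$. So Theorem \ref{thmB} amounts to the following.

\begin{thm}\label{thm:classification}
The assignment $j\mapsto\widehat R_j$ is a bijection from normalized stable coordinates to equivalence classes of $p$-complete commutative forms of $\BPn{2}$ with special fibre $\overline G$.
\end{thm}

We start with a strong form of injectivity. It also completes the proof of Theorem \ref{thmA}.

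\begin{prop}\label{prop:distinct}
Let $j$ and $j'$ be normalized stable coordinates. If $\widehat R_j$ and $\widehat R_{j'}$ are equivalent as homotopy ring spectra, then $j=j'$.
\end{prop}
\begin{proof}
Both homotopy rings become $\pi_*D$ after inverting $v_2$ and completing at $(p,v_1)$. So an equivalence induces a graded automorphism $\beta$ of $\pi_*D$, together with a strict isomorphism between the formal group law of $D$ and its pullback along $\beta$. We claim that $\beta$ is the identity on $\pi_0D$.

We have $\beta(v_2)/v_2\in1+(p,w)$. Let $\tau\in1+(p,w)$ be its $(p^2-1)$-st root. Extend $\beta$ to a $W$-linear automorphism of
\[ E_*=W\otimes_{\Z_p}\pi_*D[u]/(u^{p^2-1}-v_2) \]
by $u\mapsto\tau u$. The strict isomorphism then gives an isomorphism between $G$ and $\beta^*G$ over $E_0$, which reduces to an automorphism $g$ of $\overline G$.

This $g$ comes from a homogeneous series over $\F_p[v_2^{\pm1}]$. So $g(y)$ has coefficients in $\F_p$, and all its exponents are congruent to $1$ modulo $p^2-1$. It therefore commutes with $y\mapsto y^p$ and with $y\mapsto\zeta y$ for $\zeta\in\mu_{p^2-1}$. These generate the endomorphism ring of $\overline G$ over $\overline\F_p$, so $g$ lies in its centre $\Z_p$. Thus $g$ lifts to an automorphism of $G$, and the deformations $G$ and $\beta^*G$ are isomorphic by a map that reduces to the identity. By the universal property of $G$, the map $\beta$ is the identity on $E_0$. This proves the claim.

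For degree reasons, $\beta(\tilde v_1)=c_1\tilde v_1'$ and $\beta(\tilde v_2)=c_2\tilde v_2'+c_3\tilde v_1'^{\,p+1}$, with $c_i\in\Z_p$ and $c_1$ a unit. Hence
\[ j=\beta(j)=(c_2j'+c_3)/c_1^{p+1}. \]
Both coordinates are normalized, so $j=j'$.
\end{proof}

Surjectivity uses the rigidity of both ind-separable pieces. Lawson and Naumann prove a related uniqueness result for a fixed formal group law \cite{LN}.

\begin{lm}\label{lm:K2}
If $X$ is a $p$-complete commutative form of $\BPn{2}$ with special fibre $\overline G$, then $L_{K(2)}X\simeq D$ as commutative rings.
\end{lm}
\begin{proof}
Put $D'=L_{K(2)}X$, so that $\pi_*D'=X_*[v_2^{-1}]^\wedge_{(p,v_1)}$. The graded algebra
\[ W\otimes_{\Z_p}\pi_*D'[u]/(u^{p^2-1}-v_2) \]
is finite free and separable over $\pi_*D'$, and $H$ acts on it with invariants $\pi_*D'$. By Corollary \ref{cor:sep}, it lifts to a commutative $D'$-algebra $E'$ with an $H$-action, and $D'\simeq E'^{hH}$.

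We have $\pi_0E'=W[[v_1u^{1-p}]]$, so the formal group of $E'$ is a universal deformation of $\overline G$ \cite{LT}. By Landweber exactness, the identification of special fibres is induced by an equivalence of homotopy ring spectra $E'\simeq E$. By Theorem \ref{thm:GHM}, it refines to an equivalence of commutative rings.

The identification of special fibres is defined over $\F_p[v_2^{\pm1}]$, so it commutes with $H$. By Theorem \ref{thm:GHM} again, the equivalence $E'\simeq E$ is $H$-equivariant. Now take fixed points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classification}]
Let $X$ be as in Lemma \ref{lm:K2}. We obtain a map $X\to D$, and hence a map from $X_1=L_{K(1)}X$ to $L$. The ring $\pi_0X_1$ is $\Z_p\langle v_2/v_1^{p+1}\rangle$, where $v_1$ and $v_2$ are the generators of $\pi_*X$. The image of $v_2/v_1^{p+1}$ in $\Lambda$ lies in $w^{-1}\Z_p[[w]]^\times$. After an affine change over $\Z_p$, we therefore have $\pi_0X_1=\Zj\subset\Lambda$ for a normalized coordinate $j$. It is stable by the naturality of $\theta$.

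By Lemma \ref{lm:line}, the map $B\to L$ attached to $j$ factors through $X_1$. The tower $V_{X_1}/p$ over $\F_p[j]$ base changes to $V_L/p$. By Lemma \ref{lm:AS}, it is therefore the tower $(C_k/p)$, compatibly with the maps to $V_L/p$.

Lemma \ref{lm:tower} then shows that $B_\infty\to L\hot K$ factors equivariantly through $X_1\hot K$. The resulting map $B_\infty\hot K\to X_1\hot K$ is an isomorphism on homotopy groups modulo $p$, hence an equivalence. Taking fixed points gives an equivalence $T_j\simeq X_1$ over $L$.

We obtain a map of commutative rings
\[ X\longrightarrow\tau_{\geq0}(X_1\times_LD)\simeq\widehat R_j. \]
Any orientation of $X$ induces one of $\widehat R_j$, and by the proof of Theorem \ref{thm:existence} both homotopy rings are then polynomial on $v_1$ and $v_2$. So this map is an equivalence. This proves surjectivity, and injectivity is Proposition \ref{prop:distinct}.
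\end{proof}

With the results of \cite{Lawson,Senger}, one case of the existence problem remains. Our method does not decide it, since it uses that the ordinary locus is a curve.

\begin{ques}
Is there a prime at which $\BPn{3}$ has a commutative form?
\end{ques}

\end{document}
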